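\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exams}[theorem]{Examples}

\newcommand{\real}{\mathbb{R}}
\newcommand{\rd}{\mathbb{R}^d}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mo}{\mathring{\mathcal{M}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
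\newcommand{\dint}{\,\mathrm{d}}
\newcommand{\eb}{\hookrightarrow}
\newcommand{\Lc}{L_\infty^{\mathrm{c}}}
\newcommand{\nm}[2]{\|#1\mid #2\|}
\newcommand{\bnm}[2]{\Big\|#1\,\Big|\,#2\Big\|}
\newcommand{\ka}[1]{\|#1\|_{\mathrm{K}}}
\allowdisplaybreaks

\begin{document}

\title{Generalised Morrey spaces and uniqueness\\ for the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all generalised Morrey spaces $\M_{\varphi,2}(\rd)$, $d\geq3$, in which mild solutions of the Navier-Stokes equations are unique. Uniqueness in $L_\infty(0,T;\M_{\varphi,2}(\rd))$ holds if, and only if, the generalised Besov-Morrey space $\N^1_{\varphi,2,2}(\rd)$ is embedded into $L_\infty(\rd)$, that is, $\int_0^1t\,\varphi(t)^{-2}\dint t<\infty$. If this integral diverges, then every solution which is continuous in time, with values in the closure of the test functions, is a limit of other such solutions with the same initial value. There are then also arbitrarily small stationary solutions of finite energy. The case $\varphi(t)=t$ gives a negative answer to the uniqueness question in the critical Morrey space $\M_{3,2}(\real^3)$, left open by Lemari\'e-Rieusset. We also find the exact threshold for uniqueness in the critical Triebel-Lizorkin-Morrey spaces with $p>1$.
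\end{abstract}

\section*{Introduction}

We consider the incompressible Navier-Stokes equations
\begin{equation}\tag{NS}\label{NS}
\partial_tv-\Delta v+\dv(v\otimes v)+\nabla\pi=0,\qquad \dv v=0,\qquad v(0)=v_0,
\end{equation}
on $\rd$, $d\geq3$, in the generalised Morrey spaces $\M_{\varphi,p}(\rd)$ of Mizuhara \cite{Mi} and Nakai \cite{Na}, and in smoothness spaces built on them. Much of the interest in these scales comes from \eqref{NS}. Kato \cite{Ka} and Taylor \cite{Ta} solved it for small data in the scaling invariant Morrey spaces $\M_{d,p}(\rd)$. Kozono and Yamazaki \cite{KY} and Mazzucato \cite{Maz} developed the Besov-Morrey spaces for the same purpose.

The generalised smoothness spaces $\N^s_{\varphi,p,q}(\rd)$ and $\E^s_{\varphi,p,q}(\rd)$ are due to Nakamura, Noi and Sawano \cite{NNS}. Our starting point is the study of their embeddings by Haroske, Liu, Moura and Skrzypczak \cite{HLMS}. There the function $\varphi$ resolves limiting situations which powers cannot distinguish. In particular, embeddings into $L_\infty(\rd)$ are governed by the summability of $2^{-js}\varphi(2^{-j})^{-1}$. We show that one of these embeddings decides the uniqueness problem for \eqref{NS}.

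The existence theorems give uniqueness only under an additional bound, for instance on $\sqrt t\,\nm{v(t)}{L_\infty}$. It is a different question whether a solution in the natural class $C([0,T];A)$ is determined by its initial value. Furioli, Lemari\'e-Rieusset and Terraneo \cite{FLT} proved this for $A=L_3(\real^3)$. It is also true for the closure $\Mo_{d,p}(\rd)$ of the test functions in $\M_{d,p}(\rd)$ when $2<p\leq d$; see \cite{FLT,LR07} and the related results in \cite{Me,May,Fe}. The end-point $p=2$ is distinguished. The product $v\otimes v$ asks for $v\in L_2^{\mathrm{loc}}(\rd)$, and $\M_{d,2}(\rd)$ contains every Banach space embedded into $L_2^{\mathrm{loc}}(\rd)$ whose norm is invariant under translations and under the scaling of \eqref{NS}. Uniqueness in $C([0,T];\Mo_{3,2}(\real^3))$ was left open by Lemari\'e-Rieusset \cite{LR07}, see also \cite{LR16}, and we know of no answer in the literature.

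Theorem~\ref{main} settles this question together with its counterpart for every $\varphi\in\G_2$. Mild solutions are unique in $L_\infty(0,T;\M_{\varphi,2}(\rd))$ if, and only if, $\N^1_{\varphi,2,2}(\rd)\eb L_\infty(\rd)$, that is,
\begin{equation}\tag{D}\label{D}
\int_0^1\frac{t}{\varphi(t)^2}\dint t<\infty .
\end{equation}
The same condition characterises the absence of non-zero stationary solutions of finite energy in $\M_{\varphi,2}(\rd)$. If \eqref{D} fails, then by Theorem~\ref{nonuniq} \emph{no} solution in $C([0,T];\Mo_{\varphi,2}(\rd))$ is isolated among the solutions with the same initial value. The critical function $\varphi(t)=t$ violates \eqref{D}. So there are non-zero solutions with $v_0=0$ for which the scaling invariant quantity
\[
\sup_{0\le t\le T}\ \sup_{x\in\rd,\,r>0}\ r^{2-d}\int_{B(x,r)}|v(t,y)|^2\dint y
\]
is as small as we wish. A factor $|\log t|^a$ in $\varphi$ restores uniqueness exactly when $a>\frac12$.

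The phenomenon persists for positive smoothness. For $p>1$ we combine our construction with the embeddings of \cite{HS,HLMS} and treat the critical spaces $\E^{d/u-1}_{u,p,q}(\rd)$ with $u\le d$ and $pd\geq2u$. Uniqueness holds if $pd>2u$ and fails if $pd=2u$, see Corollary~\ref{cor-E}.

Non-uniqueness of weak solutions of finite energy was discovered by Buckmaster and Vicol \cite{BV}. Non-zero stationary solutions in $L_2$ on the torus were constructed by Luo \cite{Luo} for $d\geq4$ and by Cheskidov and Luo \cite{CL19} for $d=3$. These results, like \cite{CL22}, concern supercritical classes. At the critical scaling, Coiculescu and Palasek \cite{CP} obtained non-uniqueness for data in $BMO^{-1}$, and Fujii \cite{Fu} in Besov spaces slightly larger than $L_d(\rd)$. None of these spaces is contained in $L_2^{\mathrm{loc}}$. Cheskidov, Dai and Palasek \cite{CDP} found non-unique solutions from smooth data which blow up in $L_\infty$ at the critical rate.

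Our proof is an iteration on the Reynolds stress in the tradition of De Lellis and Sz\'ekelyhidi \cite{DS}. Building blocks shaped by the viscosity appear in \cite{CL19}. That singular stationary solutions destroy uniqueness at a limiting exponent is known for the semilinear heat equation \cite{NiS,Ter}. The new point here is the following. We concentrate a stress $\rho\,e\otimes e$ on Cantor sets whose Newtonian potential has a small fixed size $\delta$. The resulting Stokes flow absorbs a fraction of order $\delta$ of the stress and produces an error of order $\delta^2$. Such Cantor densities exist with arbitrarily small Morrey norm precisely when \eqref{D} fails.

Section~\ref{sec-prelim} contains definitions and known embeddings, and Section~\ref{sec-uniq} the uniqueness results. The building blocks are prepared in Section~\ref{sec-blocks}. In Section~\ref{sec-main} we prove the main theorem and give examples. Section~\ref{sec-smooth} is devoted to the critical smoothness spaces.

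\section{Preliminaries}\label{sec-prelim}

Throughout, $d\geq3$ and $0<T<\infty$. All spaces are defined on $\rd$, which we omit from now on. We use the same symbol for spaces of scalar, vector and matrix valued functions, and $|\cdot|$ is the Euclidean norm. By $\Lc$ we denote the bounded functions with compact support, by $B(x,r)$ an open ball, and by $\mathring A$ the closure of $C_c^\infty$ in a space $A$. The Fourier transform is normalised to be unitary on $L_2$. We write $a\lesssim b$ if $a\leq cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. In Sections~\ref{sec-blocks} and \ref{sec-main} such constants $c$ depend on $d$ only, while $C$ may depend on further fixed data.

\subsection{Generalised Morrey spaces}

\begin{definition}
Let $0<p<\infty$. The class $\G_p$ consists of all non-decreasing $\varphi:(0,\infty)\to(0,\infty)$ such that $t^{-d/p}\varphi(t)$ is non-increasing. We normalise $\varphi(1)=1$. The space $\M_{\varphi,p}$ consists of all $f\in L_p^{\mathrm{loc}}$ with
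\[
\nm{f}{\M_{\varphi,p}}:=\sup_{x\in\rd,\,r>0}\varphi(r)\Big(r^{-d}\int_{B(x,r)}|f(y)|^p\dint y\Big)^{1/p}<\infty .
\]
For $\varphi(t)=t^{d/u}$, $p\leq u<\infty$, we write $\M_{u,p}$.
\end{definition}

Cubes instead of balls give equivalent quasi-norms. Our choice makes them invariant under rotations as well as translations. For $\varphi\in\G_2$ we abbreviate
\[
X:=\M_{\varphi,2},\qquad Y:=\M_{\varphi^2,1},\qquad h(t):=t^d\varphi(t)^{-2},\qquad \omega_j:=2^{-j}\varphi(2^{-j})^{-1}.
\]
Thus $\nm fY=\sup_{x,r}h(r)^{-1}\int_{B(x,r)}|f|$, the function $h$ is non-decreasing, and $t^{-d}h(t)$ is non-increasing. Condition \eqref{D} says that $\{\omega_j\}_{j\geq0}\in\ell_2$. We have $\nm{fg}{Y}\leq\nm fX\,\nm gX$. Treating $r\leq t_0$ and $r>t_0$ separately, we get for every $t_0>0$
\begin{equation}\label{split}
\nm fY\lesssim\min\big\{\varphi(t_0)^2\nm f{L_\infty},\ \varphi(t_0)\nm fX\big\}+h(t_0)^{-1}\nm f{L_1}.
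\end{equation}
If \eqref{D} fails, then $\varphi(t)\to0$ as $t\to0$. In that case \eqref{split} shows that $L_1\cap L_\infty\eb\mathring Y$ and $L_2\cap L_\infty\eb\mathring X$, and the heat semigroup is a strongly continuous semigroup of contractions on $\mathring X$.

Finally, let $\Phi_j(x):=2^{jd}(1+2^j|x|)^{-d-1}$. Summation over dyadic annuli gives
\begin{equation}\label{Phi}
\Phi_j*|f|\lesssim\varphi(2^{-j})^{-2}\nm fY .
\end{equation}

\subsection{Morrey smoothness spaces}

Let $\theta_0\in C_c^\infty$ be radial, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq\frac32$. Put $\theta_j:=\theta_0(2^{-j}\cdot)-\theta_0(2^{1-j}\cdot)$ for $j\in\nat$, and $\Delta_jf:=(\theta_j\widehat f)^\vee$.

\begin{definition}
Let $s\in\real$, $0<p\leq u<\infty$, $0<q\leq\infty$ and $\varphi\in\G_p$. The spaces $\N^s_{\varphi,p,q}$ and $\E^s_{u,p,q}$ consist of the tempered distributions for which, respectively,
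\[
\Big(\sum_{j\geq0}2^{jsq}\nm{\Delta_jf}{\M_{\varphi,p}}^q\Big)^{1/q}\qquad\text{and}\qquad\bnm{\Big(\sum_{j\geq0}2^{jsq}|\Delta_jf|^q\Big)^{1/q}}{\M_{u,p}}
\]
is finite, with suprema if $q=\infty$. For $\varphi(t)=t^{d/u}$ the first space is denoted by $\N^s_{u,p,q}$.
\end{definition}

We need the following known facts. Theorem numbers in \cite{HLMS} refer to the arXiv version.

\begin{proposition}\label{known}
\begin{enumerate}[\bfseries\upshape (i)]
\item $\N^s_{\varphi,p,q}\eb L_\infty$ if, and only if, $\{2^{-js}\varphi(2^{-j})^{-1}\}_{j\geq0}\in\ell_{q'}$, where $\frac1{q'}=(1-\frac1q)_+$.
\item $\N^s_{u,p,\min(p,q)}\eb\E^s_{u,p,q}$. If $p>1$, then $\E^0_{u,p,2}=\M_{u,p}$.
\item If $u_1<u_2$, $\frac{p_1}{u_1}=\frac{p_2}{u_2}$ and $s_1-\frac d{u_1}=s_2-\frac d{u_2}$, then $\E^{s_1}_{u_1,p_1,q_1}\eb\E^{s_2}_{u_2,p_2,q_2}$ for all $q_1,q_2$.
\end{enumerate}
\end{proposition}

Part (i) is due to Haroske, Moura and Skrzypczak, see \cite[Theorem~4.27(iii)]{HLMS}. For (ii) see \cite[Theorem~3.3(i)]{HLMS} and \cite[Proposition~4.1]{Maz}, and for (iii) see \cite[Theorem~3.1]{HS} and \cite[Theorem~4.12]{HLMS}. By (i), condition \eqref{D} is equivalent to $\N^1_{\varphi,2,2}\eb L_\infty$.

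\subsection{The Navier-Stokes equations}

Let $\mathbb P$ be the Leray projection. For matrix fields $F$ we put
\[
\sS F:=\Delta^{-1}\mathbb P\dv F,\qquad \sB F(t):=-\int_0^te^{(t-s)\Delta}\mathbb P\dv F(s)\dint s .
\]
Both operators produce divergence free fields and annihilate scalar functions times $\Id$. We recall some standard kernel estimates, cf.\ \cite{LR16}. The kernel $\sk$ of $\sS$ is smooth outside the origin and homogeneous of degree $1-d$. Hence $\sS$ maps $\Lc$ into $L_2\cap L_\infty$. The kernel of $e^{t\Delta}\mathbb P\dv$ is bounded by a multiple of $(\sqrt t+|x|)^{-d-1}$. Hence, for $A=X$ and $A=Y$,
\begin{equation}\label{Bbound}
\nm{\sB F(t)}A\lesssim\sqrt t\,\sup_{s<t}\nm{F(s)}A .
\end{equation}
Moreover, for $j\geq0$ and $t\leq T$,
\begin{equation}\label{Bj}
|\Delta_j\sB F(t)|\leq C_T\,2^j\int_0^te^{-c4^j(t-s)}\,\Phi_j*|F(s)|\dint s .
\end{equation}
If $H\in\Lc$, $a\in C^1[0,T]$ and $a(0)=0$, then $\mathbb P\dv H=\Delta\sS H$ and an integration by parts give
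\begin{equation}\label{BS}
\sB(aH)(t)=a(t)\,\sS H-\int_0^ta'(s)\,e^{(t-s)\Delta}\sS H\dint s .
\end{equation}

\begin{definition}
\begin{enumerate}[\bfseries\upshape (i)]
\item Let $v_0\in X$ be divergence free. A measurable field $v$ with $v\in L_\infty(0,T;X)$ is a mild solution of \eqref{NS} if $v(t)=e^{t\Delta}v_0+\sB(v\otimes v)(t)$ for almost all $t\in(0,T)$.
\item A divergence free $v\in L_2^{\mathrm{loc}}$ is a stationary solution if $\int v\cdot\Delta\psi+(v\otimes v):\nabla\psi=0$ for all divergence free $\psi\in C_c^\infty$.
\end{enumerate}
\end{definition}

\section{Uniqueness}\label{sec-uniq}

The positive half of the main theorem is the easier one. It is close in spirit to the results for multiplier spaces in \cite{May,LR16}.

\begin{theorem}\label{uniq}
Let $\varphi\in\G_2$ satisfy \eqref{D}.
\begin{enumerate}[\bfseries\upshape (i)]
\item Two mild solutions in $L_\infty(0,T;X)$ with the same initial value coincide.
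\item The only stationary solution in $X\cap L_2$ is $v=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $E$ be either $L_2$ or the space $L_2^{\mathrm{unif}}$ with norm $\sup_x\nm{g}{L_2(B(x,1))}$. By the Cauchy-Schwarz inequality and \eqref{Phi},
\[
\Phi_j*(|f||g|)\lesssim2^j\omega_j\nm fX\,(\Phi_j*|g|^2)^{1/2}.
\]
As $E$ is translation invariant, it follows that
\begin{equation}\label{prod}
\nm{\Phi_j*(|f||g|)}E\lesssim2^j\omega_j\nm fX\,\nm gE .
\end{equation}
We also have
\begin{equation}\label{orth}
\nm gE^2\lesssim\sum_{j\geq0}\nm{\Delta_jg}E^2 .
\end{equation}
For $E=L_2$ this is Plancherel's theorem. For $E=L_2^{\mathrm{unif}}$ take a Schwartz function $\psi$ with $|\psi|\geq1$ on $B(0,1)$ and Fourier support in $B(0,\frac14)$. The functions $\psi(\cdot-x)\Delta_jg$ have Fourier supports of bounded overlap, and their $L_2$-norms are $\lesssim\nm{\Delta_jg}E$. This gives \eqref{orth}.

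\emph{Step 2.} Let $v_1,v_2$ be as in (i) and $z=v_1-v_2$, so that $z=\sB(v_1\otimes z+z\otimes v_2)$. Let $E=L_2^{\mathrm{unif}}$ and let $Z(t)<\infty$ be the essential supremum of $\nm{z(s)}E$ over $s<t$. By \eqref{Bj} and \eqref{prod},
\[
\nm{\Delta_jz(s)}E\leq C\omega_j\min(1,4^jt)\,Z(t),\qquad s<t,
\]
where $C$ depends on $T$ and on the norms of $v_1,v_2$. Now \eqref{orth} gives
\[
Z(t)^2\leq C\,Z(t)^2\sum_{j\geq0}\omega_j^2\min(1,4^jt)^2 .
\]
By \eqref{D} the sum tends to $0$ as $t\to0$. Hence $z=0$ on some interval $(0,t_0)$. The argument can be repeated on $(t_0,2t_0)$ with the same constants, and so on. This proves (i).

\emph{Step 3.} Let $v\in X\cap L_2$ be a stationary solution. For $j\geq1$ we have $\Delta_jv=\Delta_j\sS(v\otimes v)$, and the kernel of $\Delta_j\sS$ is $\lesssim2^{-j}\Phi_j$. For $z=v(\cdot+y)-v$ we therefore get from \eqref{prod} that $\nm{\Delta_jz}{L_2}\leq C\omega_j\nm z{L_2}$, $j\geq1$. By \eqref{D} there is $J$, independent of $y$, such that the terms $j>J$ in \eqref{orth} can be absorbed. Thus $\nm z{L_2}\leq C2^J|y|\,\nm v{L_2}$, which means that $v\in H^1$.

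By \eqref{prod} and \eqref{D}, multiplication by $v$ maps $L_2$ into $H^{-1}$. By duality it maps $H^1$ into $L_2$. So $v\in H^1\cap L_4$, and we may test the equation with $v$. This yields $\int|\nabla v|^2=\int(v\otimes v):\nabla v=0$.
\end{proof}

The next result is known, see \cite{FLT,LR07,Fe}. We include the short argument, which goes back to Meyer \cite{Me}, since we need it in all dimensions.

\begin{proposition}\label{uniq-r}
Let $2<r\leq d$. Two mild solutions in $C([0,T];\Mo_{d,r})$ with the same initial value coincide.
\end{proposition}

\begin{proof}
Let $|F|\leq|f||z|$ and $A=\sup_s\nm{f(s)}{\M_{d,r}}\nm{z(s)}{\M_{d,2}}$. Define $a>1$ by $\frac1a=\frac1r+\frac12$. For every ball $B$ of radius $\rho$ we have $\nm{F(s)}{L_a(B)}\leq A\rho^{d/a-2}$. Split the integral $\sB F(t)$ at $t-s=\tau^2$. The part $t-s>\tau^2$ is $\lesssim A/\tau$ pointwise. The other part has $L_a(B)$-norm $\lesssim A\tau\rho^{d/a-2}$. Choosing $\tau\sim A/\lambda$ we obtain
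\[
|\{x\in B:|\sB F(t,x)|>\lambda\}|\lesssim\min\big\{\rho^d,(A/\lambda)^{2a}\rho^{d-2a}\big\},\qquad\lambda>0 .
\]
Since $a>1$, integration gives $\nm{\sB F(t)}{\M_{d,2}}\leq CA$.

By compactness of $[0,T]$, each of the two solutions is the sum of a bounded field and a field of norm less than $\varepsilon$ in $L_\infty(0,T;\M_{d,r})$. Using \eqref{Bbound} for the bounded parts, we find that their difference $z$ satisfies
\[
\sup_{s<t}\nm{z(s)}{\M_{d,2}}\leq(C\varepsilon+C_\varepsilon\sqrt t\,)\sup_{s<t}\nm{z(s)}{\M_{d,2}}.
\]
We conclude as in Step~2 above.
\end{proof}

\section{Building blocks}\label{sec-blocks}

In this section $\varphi\in\G_2$ does not satisfy \eqref{D}.

\subsection{Potentials and Cantor densities}

For $f\geq0$ let
\[
\I f(x):=\int\frac{f(y)}{|x-y|^{d-1}}\dint y,\qquad \ka f:=\sup_{x\in\rd}\int\frac{f(y)}{|x-y|^{d-2}}\dint y .
\]
Then $|\sS F|\lesssim\I|F|$. The following estimates are of a familiar type in potential theory.

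\begin{lemma}\label{pot}
For $0\leq f\in\Lc$ we have
\begin{gather*}
\nm{\I f}{L_2}^2\lesssim\ka f\nm f{L_1},\qquad \nm{\I f}{L_\infty}^2\lesssim\ka f\nm f{L_\infty},\\
\nm{\I f}X^2\lesssim\ka f\nm fY,\qquad \ka{(\I f)^2}\lesssim\ka f^2 .
\end{gather*}
\end{lemma}

\begin{proof}
The first estimate follows from $\int(\I f)^2=c\iint f(x)f(y)|x-y|^{2-d}\dint x\dint y$. The second follows from $\I f\lesssim r\nm f{L_\infty}+r^{-1}\ka f$, $r>0$.

Fix $x$ and put $\sigma_j:=2^{j(d-2)}\int_{B(x,2^{-j})}f$, $j\in\mathbb Z$. Then
\begin{equation}\label{sigma}
\sum_{j\in\mathbb Z}\sigma_j\sim\int f(y)|x-y|^{2-d}\dint y\leq\ka f .
\end{equation}
We apply the first estimate to the restriction of $f$ to $B(x,2^{1-j})$, and estimate the remaining part of $\I f$ pointwise on $B(x,2^{-j})$. This gives
\begin{equation}\label{local}
2^{j(d-2)}\int_{B(x,2^{-j})}(\I f)^2\lesssim\ka f\,\sigma_{j-1}+\Big(\sum_{i<j}2^{i-j}\sigma_i\Big)^2 .
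\end{equation}
The right-hand side is $\lesssim\ka f\sum_{i<j}2^{i-j}\sigma_i$. Summation over $j$ and \eqref{sigma} yield the fourth estimate. For $i<j$ we have $\sigma_i\leq\min\{\ka f,\ 4^{-i}\varphi(2^{-j})^{-2}\nm fY\}$. So the right-hand side of \eqref{local} is also $\lesssim4^{-j}\varphi(2^{-j})^{-2}\ka f\nm fY$, which is the third estimate.
\end{proof}

The next lemma uses the classical relation between Cantor sets and capacity, cf.\ \cite[Chapter~IV]{Ca}. It contains the essential use of the divergence in \eqref{D}.

\begin{lemma}\label{cantor}
Let $0<\eta\leq\delta\leq1$. There are functions $0\leq\mu_n\in\Lc$, $n\in\nat$, supported in $[0,2^{-n}]^d$, with masses $m_n=\int\mu_n$, such that $m_n\to0$, $2^{nd}m_n\to\infty$, and
\[
\nm{\mu_n}Y\lesssim\eta,\qquad\ka{\mu_n}\lesssim\delta,\qquad\int|\xi|^{-2}|\widehat{\mu_n}(\xi)|^2\dint\xi=\delta m_n .
\]
\end{lemma}

\begin{proof}
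Let $h_*(t):=\min(h(t),t^{d-2})$, and let $\lambda_j$ be the integer power of $2$ with $\lambda_j\leq\eta h_*(2^{-j})<2\lambda_j$. Since $h_*$ is non-decreasing and $t^{-d}h_*(t)$ is non-increasing, $\lambda_j/\lambda_{j+1}$ is an integer between $1$ and $2^d$. The numbers $2^{j(d-2)}\lambda_j\sim\eta\min(\omega_j^2,1)$ do not exceed $\eta$, and their sum diverges. So there is $J=J_n\geq n$ with
\begin{equation}\label{stop}
\delta\leq\sum_{j=n}^J2^{j(d-2)}\lambda_j\leq2\delta .
\end{equation}
Start with the cube $[0,2^{-n})^d$. For $j=n,\dots,J-1$ select $\lambda_j/\lambda_{j+1}$ dyadic children of each selected cube of side $2^{-j}$. Let $\mu$ be $2^{Jd}\lambda_J$ times the characteristic function of the union of the selected cubes of side $2^{-J}$. Then each selected cube of side $2^{-j}$ has mass $\lambda_j$. Consequently
\[
\int_{B(x,2^{-j})}\mu\lesssim\begin{cases}\lambda_n,&j<n,\\ \lambda_j,&n\leq j\leq J,\\ 2^{(J-j)d}\lambda_J,&j>J.\end{cases}
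\]
This implies $\nm\mu Y\lesssim\eta$. By \eqref{sigma} and \eqref{stop} it also implies $\ka\mu\lesssim\delta$.

If $x$ lies in the support of $\mu$ and $n\leq j\leq J$, then $B(x,d2^{-j})$ has mass at least $\lambda_j$. Hence $\int\mu(y)|x-y|^{2-d}\dint y\sim\delta$ on the support, and therefore $\int|\xi|^{-2}|\widehat\mu|^2\sim\delta\int\mu$. Multiplying $\mu$ by a factor comparable to $1$ we obtain $\mu_n$ with the required identity. Finally $m_n\sim\lambda_n\to0$, and $2^{nd}\lambda_n\sim\eta\min(\varphi(2^{-n})^{-2},4^n)\to\infty$.
\end{proof}

\subsection{The stress of a Stokes flow}

The Stokes flow generated by a stress in direction $e\otimes e$ has, on average, a Reynolds stress in the same direction. Here the assumption $d\geq3$ is essential.

\begin{lemma}\label{iso}
Let $e$ be a unit vector. There are finitely many $O_i\in SO(d)$ and $\varpi_i>0$ with $\sum_i\varpi_i=1$ and the following property. If $\mu\in\Lc$ is real valued and $W_i:=\sS\big(\mu(O_i^{-1}\cdot)\,e\otimes e\big)$, then
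\[
\sum_i\varpi_i\int W_i\otimes W_i=(\alpha\,e\otimes e+\alpha'\Id)\int\frac{|\widehat\mu(\xi)|^2}{|\xi|^2}\dint\xi,\qquad\alpha:=\frac{d-2}{d(d+4)}>0,
\]
where $\alpha'$ depends on $d$ only.
\end{lemma}

\begin{proof}
For $|\zeta|=1$ put $\beta(\zeta):=(e\cdot\zeta)\big(e-(e\cdot\zeta)\zeta\big)$. The Fourier transform of $\sS(\mu\,e\otimes e)$ is $-\mathrm i|\xi|^{-1}\widehat\mu(\xi)\beta(\xi/|\xi|)$. By Plancherel's theorem,
\[
\int W_i\otimes W_i=\int|\xi|^{-2}|\widehat\mu(\xi)|^2\,(\beta\otimes\beta)(O_i\xi/|\xi|)\dint\xi .
\]
The map $O\mapsto(\beta\otimes\beta)(O\,\cdot)$ is continuous from $SO(d)$ into a finite dimensional space of matrix valued polynomials on the sphere. Its Haar average is therefore a finite convex combination of its values, which defines $O_i$ and $\varpi_i$. This average is the constant matrix given by the mean of $\beta\otimes\beta$ over the sphere. By symmetry it has the form $\alpha\,e\otimes e+\alpha'\Id$.

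With $c=e\cdot\zeta$ we have $|\beta|^2=c^2(1-c^2)$ and $(\beta\cdot e)^2=c^2(1-c^2)^2$. The means of $c^2,c^4,c^6$ are $\frac1d$, $\frac3{d(d+2)}$, $\frac{15}{d(d+2)(d+4)}$. Hence
\[
\alpha+d\alpha'=\frac{d-1}{d(d+2)},\qquad\alpha+\alpha'=\frac{d^2-1}{d(d+2)(d+4)},
\]
and the value of $\alpha$ follows.
\end{proof}

\subsection{Lattice sums}\label{sec-lattice}

Let finitely many functions $0\leq\rho_\tau\in\Lc$, $\tau\in\T$, be given, and let $m=m_n\to0$. We often suppress the index $n$. Put
\[
\Lambda:=1+\bnm{\sum_\tau\rho_\tau}{L_\infty},\qquad\ell:=(m/\Lambda)^{1/d},\qquad L:=\lceil\ell^{-1/2}\rceil .
\]
Then $\ell\to0$, $L\to\infty$ and $L\ell\to0$. Tile $\rd$ by half-open cubes $P$ of side $L\ell$. Each $P$ contains $L^d=\Lambda|P|/m$ points of $\ell\mathbb Z^d$. So we can choose pairwise disjoint sets $\Xi_\tau\subset\ell\mathbb Z^d$ with
\begin{equation}\label{sites}
\#(\Xi_\tau\cap P)=\Big\lfloor\frac1m\int_P\rho_\tau\Big\rfloor\qquad\text{for all }P\text{ and }\tau .
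\end{equation}
These sets lie in a ball independent of $n$, and $\#\Xi_\tau\leq C/m$. The balls $B(x,\ell/2)$, $x\in\ell\mathbb Z^d$, are disjoint. We write $\Sigma_\tau g:=\sum_{x\in\Xi_\tau}g(\cdot-x)$.

\begin{lemma}\label{sum}
Let $\T'\subset\T$. For $\tau\in\T'$ let $g_n^\tau\geq0$ vanish outside $B(0,\ell/2)$ and satisfy $\int g_n^\tau\leq A_1m$ and $\nm{g_n^\tau}Y\leq A_2$. Then
\[
\limsup_{n\to\infty}\bnm{\sum_{\tau\in\T'}\Sigma_\tau g_n^\tau}Y\leq\max\Big\{3^dA_2,\ A_1\bnm{\sum_{\tau\in\T'}\rho_\tau}Y\Big\}.
\]
\end{lemma}

\begin{proof}
Fix $t_0>0$ and integrate the sum over a ball $B(y,r)$. If $r\leq\ell$, at most $3^d$ sites contribute, and the integral is at most $3^dA_2h(r)$. If $\ell<r\leq t_0$, it is at most
\[
(4r/\ell)^dA_1m\leq4^dA_1\Lambda\,\varphi(t_0)^2h(r).
\]
If $r>t_0$, the contributing sites lie in cubes $P\subset B(y,r+2dL\ell)$. By \eqref{sites} the integral is then at most
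\[
A_1\bnm{\sum_{\tau\in\T'}\rho_\tau}Y\,h(r)\,(1+2dL\ell/t_0)^d .
\]
Let first $n\to\infty$ and then $t_0\to0$.
\end{proof}

\begin{lemma}\label{field}
Let $\tau\in\T$ and $\nu\in\{\frac14,\frac12\}$. Let $G_n$ be bounded matrix fields which vanish outside $B(0,\nu\ell/2)$ and satisfy $\nm{G_n}{L_1}\leq Cm$. Put $\overline G_n:=m^{-1}\int G_n$. Then
\[
\sS\big(\Sigma_\tau G_n-\rho_\tau\overline G_n\big)-\Sigma_\tau\big(\chi_{B(0,\nu\ell)}\,\sS G_n\big)\longrightarrow0\qquad\text{in }L_2\cap L_\infty,\text{ and hence in }X .
\]
\end{lemma}

\begin{proof}
Fix $0<\varepsilon<1$ and write $\sk=\sk_1+\sk_2$ with $\sk_1=\theta_0(\cdot/\varepsilon)\sk$. If $\ell\leq\varepsilon$, then $\sS G_n=\sk_1*G_n$ on $B(0,\nu\ell)$. So the difference in question equals
\[
\sk_2*\big(\Sigma_\tau G_n-\rho_\tau\overline G_n\big)-\sk_1*(\rho_\tau\overline G_n)+\Sigma_\tau\big(\chi_{\rd\setminus B(0,\nu\ell)}\,\sk_1*G_n\big).
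\]
The last two terms are supported in a fixed ball. The second is bounded by $C\varepsilon$. The third is bounded at a point $y$ by
\[
C\sum_{x\in\ell\mathbb Z^d:\ \nu\ell\leq|y-x|\leq2\varepsilon}\ell^d\,|y-x|^{1-d}\leq C\varepsilon .
\]
For the first term we use $|\sk_2(y)|+|\nabla\sk_2(y)|\leq C_\varepsilon(1+|y|)^{1-d}$. On each cube $P$ we replace the kernel by its value at one point, at the cost of a factor $CL\ell$. By \eqref{sites}, the masses of $\Sigma_\tau G_n$ assigned to $P$ and of $\rho_\tau\overline G_n$ on $P$ differ by at most $Cm=C\Lambda L^{-d}|P|$. Hence the first term is bounded by $C_\varepsilon(L\ell+L^{-d})(1+|y|)^{1-d}$, which tends to $0$ in $L_2\cap L_\infty$. Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\section{Non-uniqueness in generalised Morrey spaces}\label{sec-main}

\subsection{Some preparation}

Let $\varphi\in\G_2$ violate \eqref{D}. We treat two cases at once.
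\begin{enumerate}[\bfseries\upshape (a)]
\item \emph{Evolution.} Here $I=[0,T]$, $\sL=\sB$, and $v^*\in C(I;\mathring X)$ is a given mild solution. A field $F$ is called \emph{admissible} if it is a finite sum of terms $a(t)H(x)$ with $a\in C^1(I)$, $a(0)=0$, and $H\in\Lc$ symmetric.
\item \emph{Stationary case.} Here $I$ is a single point, $\sL=\sS$ and $v^*=0$. The admissible fields are the symmetric $F\in\Lc$.
\end{enumerate}
For admissible $F$ we put
\[
v_F:=v^*+\sL F,\qquad R(F):=F+v^*\otimes v^*-v_F\otimes v_F .
\]
By \eqref{BS} we have $v_F\in C(I;\mathring X)$ and $R(F)\in C(I;\mathring Y)$. In case (a), $v_F(0)=v^*(0)$ and $R(F)(0)=0$. If $R(F)$ were a scalar function times $\Id$, then $v_F$ would be a solution.

We measure the distance from this situation as follows. For a symmetric matrix $M$ with eigenvalues $\lambda_l$ and orthonormal eigenvectors $e_l$ let
\[
N(M):=\operatorname{tr}M-d\lambda_{\min}=\sum_l(\lambda_l-\lambda_{\min}).
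\]
The function $N$ is subadditive, positively homogeneous, and unchanged when multiples of $\Id$ are added. It is comparable to the norm of the trace free part of $M$. Moreover $N(e\otimes e)=1$ for unit vectors $e$, and
\begin{equation}\label{spec}
M=\lambda_{\min}\Id+\sum_l(\lambda_l-\lambda_{\min})\,e_l\otimes e_l .
\end{equation}
We put $[R]:=\sup_{t\in I}\nm{N(R(t))}Y$.

\begin{proposition}\label{step}
There are $\vartheta\in(0,1)$ and $C_0>0$, depending on $d$ only, with the following property. If $F$ is admissible and $[R(F)]<\Gamma\leq1$, then there are admissible fields $H_n$ such that $w_n:=\sL H_n$ satisfies
\[
[R(F+H_n)]<\vartheta\,\Gamma\qquad\text{and}\qquad\sup_{t\in I}\nm{w_n(t)}X\leq C_0\sqrt\Gamma
\]
for all large $n$, and $\sup_{t\in I}|\int w_n(t)\cdot\psi|\to0$ for every $\psi\in C_c^\infty$.
\end{proposition}

\begin{proof}
We use constants $0<c_0\leq\delta\leq1$ and $\varepsilon>0$, which are fixed in Step~4 and depend on $d$ only. Put $\eta:=c_0\Gamma$ and $\gamma:=\alpha\delta$. The symbol $o(1)$ refers to $n\to\infty$, uniformly in $t\in I$.

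\emph{Step 1. Decomposition of the stress.} Let $R=R(F)$. In case (a) take points $t_k=kT/K$, $0\leq k\leq K$, and a smooth partition of unity $\{b_k\}$ on $I$ with $b_k\geq0$ and $b_k(t)=0$ for $|t-t_k|\geq T/K$. Put $R_0=0$. For $k\geq1$ approximate $R(t_k)$ in $Y$ by a symmetric $R_k\in\Lc$ which takes finitely many values. For large $K$ we can achieve
\begin{equation}\label{approx}
\Big[R-\sum_kb_kR_k\Big]\leq\varepsilon\Gamma,\qquad\nm{N(R_k)}Y\leq\Gamma .
\end{equation}
In case (b) we do the same with one index $k=1$ and $b_1=1$.

Define $a_k\geq0$ by $a_k+\gamma a_k^2=b_k$. These functions are smooth, and $b_k/2\leq a_k\leq b_k$. In case (a), $a_k(0)=0$ for $k\geq1$. At most two $b_k$ are non-zero at any time, so $\sum_kb_k^2\geq\frac12$, and
\begin{equation}\label{gain}
\sum_ka_k=1-\gamma\sum_ka_k^2\leq1-\frac\gamma8 .
\end{equation}

For $k\geq1$ we use \eqref{spec} to write
\[
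R_k\equiv\sum_l\rho_{k,l}\,e_{k,l}\otimes e_{k,l},\qquad\sum_l\rho_{k,l}=N(R_k),
\]
with finitely many constant unit vectors $e_{k,l}$ and $0\leq\rho_{k,l}\in\Lc$. Here $\equiv$ means equality up to a scalar function times $\Id$. For each $e_{k,l}$ let $O_i,\varpi_i$ be given by Lemma~\ref{iso}. Let $\T$ be the set of all triples $\tau=(k,l,i)$, and $\T_k$ the subset with first entry $k$. Put
\[
\rho_\tau:=\varpi_i\rho_{k,l},\qquad e_\tau:=e_{k,l},\qquad O_\tau:=O_i,\qquad a_\tau:=a_k .
\]
Then $\sum_{\tau\in\T_k}\rho_\tau=N(R_k)$.

\emph{Step 2. The perturbation.} Take $\mu_n$ and $m=m_n$ from Lemma~\ref{cantor}, and $\ell$, $\Xi_\tau$ from Section~\ref{sec-lattice}. Since $2^{nd}m_n\to\infty$, the function $\mu^\tau:=\mu_n(O_\tau^{-1}\cdot)$ vanishes outside $B(0,\ell/8)$ for large $n$. Define
\[
W^\tau:=\sS(\mu^\tau e_\tau\otimes e_\tau),\qquad V^\tau:=\chi_{B(0,\ell/4)}W^\tau,\qquad U^\tau:=\chi_{B(0,\ell/2)}\,\sS(V^\tau\otimes V^\tau).
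\]
Lemma~\ref{pot}, applied to $\mu^\tau$, gives $\ka{\,|V^\tau|^2}\lesssim\delta^2$ and the bounds for $V^\tau$ below. Applied to $|V^\tau|^2$, it gives those for $U^\tau$:
\begin{equation}\label{VU}
\nm{V^\tau}{L_2}^2\lesssim\delta m,\qquad\nm{U^\tau}{L_2}^2\lesssim\delta^3m,\qquad\nm{V^\tau}X^2+\nm{U^\tau}X^2\lesssim\eta .
\end{equation}
Since $\int_{B(0,\ell)}\I f\lesssim\ell\nm f{L_1}$, we also have
\begin{equation}\label{L1}
\nm{\Sigma_\tau V^\tau}{L_1}+\nm{\Sigma_\tau U^\tau}{L_1}\leq C\ell\longrightarrow0 .
\end{equation}
Let $D^\tau:=m^{-1}\int V^\tau\otimes V^\tau$. For $|y|\geq\ell/4$ we have $|W^\tau(y)|\lesssim m|y|^{1-d}$. Hence $D^\tau$ differs from $m^{-1}\int W^\tau\otimes W^\tau$ by at most $Cm\ell^{2-d}\leq C\ell^2$. By Lemmas~\ref{cantor} and \ref{iso},
\[
\sum_i\varpi_iD^{(k,l,i)}\equiv\gamma\,e_{k,l}\otimes e_{k,l}+o(1).
\]
By the choice of $a_k$ it follows that
\begin{equation}\label{mean}
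\sum_\tau\rho_\tau\big(a_\tau\,e_\tau\otimes e_\tau+a_\tau^2D^\tau\big)\equiv\sum_kb_kR_k+o(1)\qquad\text{in }Y .
\end{equation}
The admissible field which we add to $F$ is
\begin{equation}\label{Hn}
H_n:=\sum_\tau a_\tau\big(\Sigma_\tau\mu^\tau-\rho_\tau\big)\,e_\tau\otimes e_\tau+\sum_\tau a_\tau^2\big(\Sigma_\tau(V^\tau\otimes V^\tau)-\rho_\tau D^\tau\big).
\end{equation}

\emph{Step 3. The velocity.} Put $\widetilde w_n:=\sum_\tau\Sigma_\tau(a_\tau V^\tau+a_\tau^2U^\tau)$. The terms belonging to different sites have disjoint supports, so
\[
|\widetilde w_n|^2\leq2\sum_ka_k\sum_{\tau\in\T_k}\Sigma_\tau\big(|V^\tau|^2+|U^\tau|^2\big).
\]
By Lemma~\ref{sum}, \eqref{VU} and \eqref{approx}, the inner sum has $Y$-norm $\lesssim\Gamma$ for large $n$. Thus $\nm{\widetilde w_n(t)}X^2\lesssim\Gamma$, and all $\Sigma_\tau V^\tau$, $\Sigma_\tau U^\tau$ are bounded in $X$. We claim that
\begin{equation}\label{wn}
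w_n=\widetilde w_n+o(1)\qquad\text{in }X .
\end{equation}
By Lemma~\ref{field}, the operator $\sS$ maps the two time independent fields in \eqref{Hn} which belong to $\tau$ to $\Sigma_\tau V^\tau+o(1)$ and $\Sigma_\tau U^\tau+o(1)$. This proves \eqref{wn} in case (b). In case (a) there remain the integral terms in \eqref{BS}. Let $f_n$ be one of $\Sigma_\tau V^\tau$, $\Sigma_\tau U^\tau$. Then $\nm{e^{s\Delta}f_n}X$ is bounded. It tends to $0$ for each $s>0$, by \eqref{L1} and because $e^{s\Delta}$ maps $L_1$ into $L_2\cap L_\infty$. So $\int_0^T\nm{e^{s\Delta}f_n}X\dint s\to0$, and \eqref{wn} follows.

The two assertions about $w_n$ follow from \eqref{wn} and \eqref{L1}. Moreover, \eqref{split} and \eqref{L1} show that $\widetilde w_n=o(1)$ in $Y$. The set $v_F(I)$ is compact in $\mathring X$, so $v_F$ is a bounded field up to an error which is arbitrarily small in $L_\infty(I;X)$. Hence
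\begin{equation}\label{cross}
v_F\otimes w_n+w_n\otimes v_F=o(1)\qquad\text{in }Y .
\end{equation}

\emph{Step 4. The new stress.} We have
\[
R(F+H_n)=R+H_n-w_n\otimes w_n-v_F\otimes w_n-w_n\otimes v_F .
\]
By \eqref{wn} we may replace $w_n\otimes w_n$ by $\widetilde w_n\otimes\widetilde w_n$. Its terms $a_\tau^2\Sigma_\tau(V^\tau\otimes V^\tau)$ cancel those in $H_n$. With \eqref{mean} and \eqref{cross} we arrive at
\[
R(F+H_n)\equiv R-\sum_kb_kR_k+\sum_\tau a_\tau\Sigma_\tau E^\tau+o(1)\qquad\text{in }Y,
\]
where
\[
E^\tau:=\mu^\tau e_\tau\otimes e_\tau-a_\tau^2\big(V^\tau\otimes U^\tau+U^\tau\otimes V^\tau\big)-a_\tau^3\,U^\tau\otimes U^\tau .
\]
We have $N(E^\tau)\leq g^\tau:=\mu^\tau+c_1(|V^\tau||U^\tau|+|U^\tau|^2)$, and $g^\tau$ does not depend on $t$. By \eqref{VU},
\[
\int g^\tau\leq(1+c_2\delta^2)m,\qquad\nm{g^\tau}Y\leq c_3\eta,
\]
where $c_1,c_2,c_3$ depend on $d$ only. Choose $\delta\in(0,1]$ so small that
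\[
\vartheta_0:=\Big(1-\frac{\alpha\delta}8\Big)(1+c_2\delta^2)<1,
\]
and put $c_0:=\min(\delta,3^{-d}/c_3)$. Then Lemma~\ref{sum} gives, for each $k$,
\[
\limsup_{n\to\infty}\bnm{\sum_{\tau\in\T_k}\Sigma_\tau g^\tau}Y\leq(1+c_2\delta^2)\Gamma .
\]
Together with \eqref{approx} and \eqref{gain} this yields $\limsup_n[R(F+H_n)]\leq(\varepsilon+\vartheta_0)\Gamma$. It remains to take $\varepsilon=(1-\vartheta_0)/3$ and $\vartheta=\vartheta_0+2\varepsilon$.
\end{proof}

\subsection{The main results}

\begin{theorem}\label{nonuniq}
Let $\varphi\in\G_2$ violate \eqref{D}, and let $\varepsilon>0$.
\begin{enumerate}[\bfseries\upshape (i)]
\item For every mild solution $v^*\in C([0,T];\Mo_{\varphi,2})$ there is a mild solution $v\in C([0,T];\Mo_{\varphi,2})$ with $v(0)=v^*(0)$ and
\[
0<\sup_{0\leq t\leq T}\nm{v(t)-v^*(t)}{\M_{\varphi,2}}<\varepsilon .
\]
\item There is a stationary solution $v\in\Mo_{\varphi,2}$ with $0<\nm v{\M_{\varphi,2}}<\varepsilon$.
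\end{enumerate}
\end{theorem}

\begin{proof}
Let $g\in C_c^\infty$ be divergence free and non-zero, and $H=\nabla g+(\nabla g)^{\mathsf T}$. Then $\sS H=g$. Put $F_0=\sigma tH$ in case (a) and $F_0=\sigma H$ in case (b). Given $\Gamma_0\in(0,1]$, we choose $\sigma>0$ so small that $[R(F_0)]<\Gamma_0$ and $\sup_t\nm{\sL F_0(t)}X\leq\sqrt{\Gamma_0}$. We have $\sL F_0\neq0$, in case (a) by \eqref{BS} and the Fourier transform. So there are $t_*\in I$ and $\psi\in C_c^\infty$ with $\int\sL F_0(t_*)\cdot\psi=1$.

Let $\Gamma_i:=\vartheta^i\Gamma_0$. Proposition~\ref{step} provides, by induction, admissible fields $F_i$ such that $v_i:=v_{F_i}$ satisfies
\[
[R(F_i)]<\Gamma_i,\qquad\sup_t\nm{v_{i+1}(t)-v_i(t)}X\leq C_0\sqrt{\Gamma_i},
\]
and $|\int(v_{i+1}-v_i)(t_*)\cdot\psi|\leq2^{-i-2}$. Hence $v_i$ converges in $C(I;\mathring X)$ to some $v$ with $\sup_t\nm{v(t)-v^*(t)}X\lesssim\sqrt{\Gamma_0}$, which is less than $\varepsilon$ for small $\Gamma_0$. Also $v\neq v^*$, because $\int(v-v^*)(t_*)\cdot\psi\geq\frac12$.

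Let $R_i^\circ$ be the trace free part of $R(F_i)$. Then $R_i^\circ\to0$ in $C(I;Y)$, and
\[
v_i=v^*+\sL\big(v_i\otimes v_i-v^*\otimes v^*+R_i^\circ\big).
\]
In case (a) we pass to the limit by \eqref{Bbound}. As $v^*-\sB(v^*\otimes v^*)=e^{t\Delta}v^*(0)$, we obtain $v=e^{t\Delta}v^*(0)+\sB(v\otimes v)$. In case (b) we have $\Delta v_i=\mathbb P\dv F_i$, that is,
\[
\int v_i\cdot\Delta\phi+(v_i\otimes v_i+R_i^\circ):\nabla\phi=0
\]
for all divergence free $\phi\in C_c^\infty$. In the limit, $v$ is a stationary solution.
\end{proof}

\begin{theorem}\label{main}
Let $d\geq3$, $\varphi\in\G_2$ and $0<T<\infty$. The following assertions are equivalent.
\begin{enumerate}[\bfseries\upshape (i)]
\item $\int_0^1t\,\varphi(t)^{-2}\dint t<\infty$.
\item $\N^1_{\varphi,2,2}\eb L_\infty$.
\item Mild solutions in $L_\infty(0,T;\M_{\varphi,2})$ are determined by their initial values.
\item The only mild solution in $C([0,T];\Mo_{\varphi,2})$ with $v_0=0$ is $v=0$.
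\item The only stationary solution in $\M_{\varphi,2}\cap L_2$ is $v=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{known}(i) shows that (i) and (ii) are equivalent. By Theorem~\ref{uniq}, (i) implies (iii) and (v), and (iii) implies (iv).

Suppose that (i) fails. The function $\widetilde\varphi(t):=\max(\varphi(t),t^{d/2})$ belongs to $\G_2$ and coincides with $\varphi$ on $(0,1]$. Moreover $\M_{\widetilde\varphi,2}=\M_{\varphi,2}\cap L_2$. Theorem~\ref{nonuniq}, applied to $\widetilde\varphi$ and $v^*=0$, shows that (iv) and (v) fail.
\end{proof}

\begin{exams}
\begin{enumerate}[\bfseries\upshape (i)]
\item Let $\varphi(t)=t^{d/u}$, $2\leq u<\infty$. Uniqueness in $C([0,T];\Mo_{u,2})$ holds if, and only if, $u>d$. The case $u=d=3$ is the question from \cite{LR07}. Together with Proposition~\ref{uniq-r} we see that, for $2\leq p\leq d$, uniqueness in $C([0,T];\Mo_{d,p})$ holds if, and only if, $p>2$.
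\item Let $v^*\in C([0,T];L_d)$ be a mild solution, for instance the local classical solution with an initial value in $C_c^\infty$. It is unique in this class. Since $L_d\eb\Mo_{d,2}$, it is nevertheless a limit of other solutions with the same initial value in $C([0,T];\Mo_{d,2})$, a class with the same scaling.
\item Let $a>0$ and $\varphi(t)=t\,\big(1+a^{-1}\log_+(1/t)\big)^a$. Then $\varphi\in\G_2$, and uniqueness holds if, and only if, $a>\frac12$. For $0<a\leq\frac12$ it fails even though the space is locally subcritical.
\end{enumerate}
\end{exams}

\begin{remark}
The non-zero solutions with $v_0=0$ violate the energy inequality, so the results say nothing about Leray-Hopf solutions. For $d=2$ the constant $\alpha$ in Lemma~\ref{iso} vanishes, and the method does not apply.
\end{remark}

\section{Critical Morrey smoothness spaces}\label{sec-smooth}

For $\varphi(t)=t$ we know how many scales each Cantor density occupies. This yields additional smoothness. In this section the implicit constants may also depend on $p$, $q$ and $T$.

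\begin{theorem}\label{thm-N}
Let $\varphi(t)=t$, $1<p,q<\infty$ and $Z:=\N^{2/p-1}_{pd/2,p,q}$. The solution in Theorem~\ref{nonuniq}(i) can be chosen such that
\[
v-v^*\in C([0,T];\mathring Z)\qquad\text{and}\qquad\sup_t\nm{v(t)-v^*(t)}Z<\varepsilon .
\]
\end{theorem}

\begin{proof}
\emph{Step 1.} Put $s=\frac2p-1<1$ and $u=pd/2$. For admissible $H$, \eqref{Bj} gives $\nm{\Delta_j\sB H(t)}{L_u}\leq C2^{-j}$, and each $\Delta_j\sB H$ is continuous in $t$ with values in $L_u$. Hence $\sB H$ is continuous with values in the classical Besov space $B^s_{u,1}$, which is embedded into $\mathring Z$. It therefore suffices to show that the fields $w_n$ in Proposition~\ref{step} satisfy
\begin{equation}\label{claim}
\limsup_{n\to\infty}\,\sup_t\nm{w_n(t)}Z\lesssim\Gamma^{1-1/q}.
\end{equation}
Indeed, in the proof of Theorem~\ref{nonuniq} we can then make $\sum_i(v_{i+1}-v_i)$ converge in $C([0,T];\mathring Z)$ with norm $\lesssim\Gamma_0^{1-1/q}$. The initial term $\sB F_0$ is small in this space when $\sigma$ is small.

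\emph{Step 2.} We use the notation from the proof of Proposition~\ref{step}. Now $Y=\M_{d/2,1}$, $\delta\sim1$ and $\eta\sim\Gamma$. Let $f^\tau:=\mu^\tau+|V^\tau|^2$. By \eqref{Hn},
\begin{equation}\label{Hbound}
|H_n|\lesssim\sum_\tau a_\tau\big(\rho_\tau+\Sigma_\tau f^\tau\big).
\end{equation}
Lemma~\ref{sum} gives $\nm{H_n(t)}Y\lesssim\Gamma$ for large $n$. By \eqref{Bj}, $\nm{\Delta_jw_n(t)}Y\lesssim2^{-j}\Gamma$. Put
\[
\kappa_{n,j}:=2^{-j}\sup_t\nm{\Delta_jw_n(t)}{L_\infty}.
\]
Since $\nm f{\M_{u,p}}^p\leq\nm fY\,\nm f{L_\infty}^{p-1}$, we obtain
\begin{equation}\label{Zbound}
\nm{w_n(t)}Z^q\lesssim\Gamma^{q/p}\sum_{j\geq0}\kappa_{n,j}^{q/p'}.
\end{equation}

\emph{Step 3.} In Lemma~\ref{cantor} we now have $2^{j(d-2)}\lambda_j\sim\eta$. So \eqref{stop} gives $J_n-n+1\lesssim1/\eta$. Furthermore,
\[
\nm{f^\tau}{L_1}\lesssim\eta\,2^{-n(d-2)},\qquad\nm{f^\tau}Y\lesssim\eta,\qquad\nm{f^\tau}{L_\infty}\lesssim\eta\,4^{J_n},
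\]
where the last bound uses the second estimate of Lemma~\ref{pot}. We apply these three bounds for $j<n$, for $n\leq j\leq J_n$ (with \eqref{Phi}) and for $j>J_n$, respectively. This gives
\[
4^{-j}\nm{\Phi_j*f^\tau}{L_\infty}\lesssim\eta\,2^{-\operatorname{dist}(j,[n,J_n])}.
\]
Consider the convolution of \eqref{Hbound} with $\Phi_j$ at a point $y$. At most $5^d$ sites $x$ satisfy $|y-x|<2\ell$. Each of the other sites contributes
\[
\lesssim m\,\Phi_j(y-x)\lesssim\Lambda\int_{x+[0,\ell)^d}\Phi_j(y-z)\dint z,
\]
so together they contribute $\lesssim\Lambda$. The same holds for the functions $\rho_\tau$. By \eqref{Bj},
\[
\kappa_{n,j}\lesssim\Lambda4^{-j}+\eta\,2^{-\operatorname{dist}(j,[n,J_n])}.
\]
The number $\Lambda$ does not depend on $n$. For fixed $j$ we have $\kappa_{n,j}\to0$, by \eqref{wn} and \eqref{L1}. By dominated convergence $\sum_j\min(\kappa_{n,j},\Lambda4^{-j})^{q/p'}\to0$, and therefore
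\[
\limsup_{n\to\infty}\sum_{j\geq0}\kappa_{n,j}^{q/p'}\lesssim\eta^{q/p'-1}.
\]
Together with \eqref{Zbound} and $\eta\sim\Gamma$ this proves \eqref{claim}.
\end{proof}

\begin{corollary}\label{cor-E}
Let $1<p\leq u\leq d$, $pd\geq2u$, $s=\frac du-1$ and $0<q\leq\infty$, with $q\leq2$ if $s=0$. Then $\E^s_{u,p,q}\eb\M_{d,2}$. Mild solutions in $C([0,T];\mathring{\E}^s_{u,p,q})$ are determined by their initial values if, and only if, $pd>2u$. If $pd=2u$, then every such solution is a limit, in this class, of other solutions with the same initial value.
\end{corollary}

\begin{proof}
Let $r=pd/u\in[2,d]$. By Proposition~\ref{known}(ii) and (iii),
\[
\E^s_{u,p,q}\eb\E^0_{d,r,2}=\M_{d,r}\eb\M_{d,2}.
\]
If $r>2$, uniqueness follows from Proposition~\ref{uniq-r}. If $r=2$, then $u=pd/2$ and $s=\frac2p-1$. Choose $1<p_1<p$. By Proposition~\ref{known}(ii) and (iii) again,
\[
\N^{2/p_1-1}_{p_1d/2,\,p_1,\,p_1}\eb\E^{2/p_1-1}_{p_1d/2,\,p_1,\,p_1}\eb\E^s_{u,p,q},
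\]
and Theorem~\ref{thm-N} applies.
\end{proof}

\begin{remark}
The choice $q=2$ covers the Sobolev-Morrey spaces. So for every $0\leq s<1$ uniqueness fails in the scaling invariant space of order $s$ built on $\M_{d/(1+s),\,2/(1+s)}$. We do not settle the borderline $pd=2u$ for $p\leq1$, nor the Besov-Morrey spaces on this line with $q\leq1$.
\end{remark}

\end{document}
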